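\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{definition}{Definition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\id}{{\rm id}}
\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title[Ideal MHD with an arbitrary frozen-in field]{Global weak solutions and anomalous dissipation for ideal magnetohydrodynamics in two and more dimensions}
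\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Ideal magnetohydrodynamics; frozen-in field; global existence; anomalous dissipation; convex integration}

\begin{document}

\begin{abstract}
We study the ideal incompressible MHD equations on $\T^d$, $d\ge2$. The case of main interest is $d=2$, which has so far resisted convex integration. We prove that every finite-energy datum has a global weak solution that is strongly continuous in $L^2$. Its energy equals the initial energy outside an arbitrarily short initial layer, in which the excess is arbitrarily small. For every initial magnetic field and a dense set of initial velocities, we obtain infinitely many solutions with constant energy and infinitely many with strictly decreasing energy. The same holds for flat vortex sheets in a parallel field of any strength. In all these solutions the magnetic field is frozen into a flow of Sobolev homeomorphisms, so the dissipation occurs without reconnection. The proof adapts S.~Li's scheme for the general vortex sheet problem. The travelling dipoles are replaced by jets that outrun the fluid and then retrace their path, and the iteration starts from an evolution damped by the $L^\infty$-norm of the rate of strain.
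\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Cauchy problem for ideal magnetohydrodynamics}

An inviscid, perfectly conducting, incompressible fluid on $\T^d=\R^d/\Z^d$ obeys the ideal magnetohydrodynamic (MHD) equations
\begin{equation}\label{MHD}
\begin{cases}
\p_tu+\Div(u\otimes u-B\otimes B)+\na p=0,\\
\p_tB+\Div(B\otimes u-u\otimes B)=0,\\
\Div u=\Div B=0\qquad\qquad\text{in }]0,\infty[\times\T^d,
\end{cases}
\end{equation}
for the velocity $u$, the magnetic field $B$, and the total pressure $p$. Smooth solutions conserve the energy
\[
E(t)=\frac12\int_{\T^d}\big(|u(t,x)|^2+|B(t,x)|^2\big)\dd x .
\]
They also obey Alfv\'en's theorem: the second equation, known as the induction equation, says that $B$ is pushed forward by the flow of $u$. We shall work with weak solutions that retain this structure.

Let $\mathcal S$ be the set of measure-preserving homeomorphisms $X$ of $\T^d$, lifted to $\R^d$, such that $X-\id$ and $X^{-1}-\id$ are periodic and lie in $W^{1,s}$ for all $s<\infty$. Put
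\[
\mathsf d_s(X,Y)=\|X-Y\|_{W^{1,s}}+\|X^{-1}-Y^{-1}\|_{W^{1,s}}.
\]

\begin{definition}\label{def}
A frozen-in triple $(u,B,X)$ consists of solenoidal fields $u,B\in C([0,\infty[;L^2(\T^d))$ and a path $t\mapsto X_t\in\mathcal S$, continuous for every $\mathsf d_s$, such that for each $t\ge0$
\begin{equation}\label{frozen}
X_t=\id+\int_0^tu(\tau,X_\tau)\dd\tau,\qquad B(t,X_t)=\na X_t\,B(0)\qquad\text{a.e. in }\T^d.
\end{equation}
It is a Lagrangian weak solution if, in addition, \eqref{MHD} holds in the sense of distributions for some distribution $p$.
\end{definition}

We address two questions. To our knowledge both have been open for $d=2$, even without the requirement \eqref{frozen}.
\begin{itemize}
\item Does every finite-energy datum have a global weak solution? The energy bound alone does not allow one to pass to the limit in $u\otimes u-B\otimes B$.
\item Can weak solutions dissipate energy, or be nonunique under the energy inequality, when the magnetic field permeates the whole fluid?
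\end{itemize}

\subsection{Rigidity in the plane}

For $d=2$ the induction equation is a transport equation for the magnetic potential. The potential lies in $H^1$, and this makes the equation rigid already in the energy class. Faraco--Lindberg~\cite{FL} proved that the mean-square magnetic potential is conserved. In particular, a nonzero planar magnetic field cannot have compact support in time, in contrast to the three-dimensional case; see Faraco--Lindberg--Sz\'ekelyhidi~\cite{FLS}. Moreover, the $\Lambda$-convex hull of the planar system has empty interior. This obstruction is discussed in the recent work of Miao--Nie--Ye~\cite{MNY2}, where nonuniqueness for the viscous and resistive planar system is obtained by a different mechanism.

\subsection{Convex integration and temporal glueing}

Convex integration was introduced for the Euler equations ($B=0$) by De Lellis--Sz\'ekelyhidi~\cite{DS1,DS2}. Wiedemann~\cite{Wi} obtained global weak solutions for all $L^2$-data, with an initial jump of the energy. Infinitely many solutions obeying the energy inequality exist for a dense set of data (Sz\'ekelyhidi--Wiedemann~\cite{SW}) and for the flat vortex sheet (Sz\'ekelyhidi~\cite{Sz}). Very recently, Demmel--Wiedemann~\cite{DW} achieved the energy inequality for all $L^2$-data. Their proof takes convex combinations and mollifications of subsolutions, and neither operation preserves the induction equation.

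For ideal MHD with $d=3$, nonconservative solutions were constructed by Faraco--Lindberg--Sz\'ekelyhidi~\cite{FLS,FLS2} and Beekie--Buckmaster--Vicol~\cite{BBV}. The solutions in~\cite{BLN,MNY1} depend on two variables only, but their magnetic field is normal to the plane and behaves as a passive scalar. Closest to the present paper is the work of Enciso--Pe\~nafiel-Tom\'as--Peralta-Salas~\cite{EPP}. They keep the induction equation exact by pushing $B$ forward with a volume-preserving diffeomorphism at each stage, and obtain H\"older continuous dissipative solutions. The H\"older theory has since been advanced by Giardi--Sz\'ekelyhidi~\cite{GS1,GS2}. These works do not treat the Cauchy problem for general data. Furthermore, as explained in~\cite[\S2.1]{EPP}, the waves used there must be almost constant along field lines, which leaves too few directions when $d=2$.

Our starting point is a different type of scheme. Bru\`e--Colombo--Kumar~\cite{BCK} cancel the Reynolds stress by a very small dipole that travels very fast. Li~\cite{Li} turned this into a perturbation lemma that removes a stress of size $\delta$ in $L^\infty_tL^1_x$ at a cost $\sqrt\delta$ in $L^\infty_tL^2_x$, with the same bound for the vorticity in $L^\infty_tL^1_x$. He combined the lemma with a glueing of approximate solutions on time windows accumulating at $t=0$, and thereby solved the 2D Euler equations for vortex sheets of arbitrary sign. We show that a suitable small and fast block can cross magnetic field lines in any direction at a negligible cost in magnetic energy.

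\subsection{Main results}

Throughout, $d\ge2$ and all initial data are solenoidal. A datum $(u_0,B_0)$ is called \emph{magnetostatic} if $u_0$ is constant and $\Div(B_0\otimes B_0)$ is a gradient.

\begin{theorem}\label{thm:all}
For any $u_0,B_0\in L^2(\T^d)$ and $\e>0$, there is a Lagrangian weak solution with initial datum $(u_0,B_0)$ such that
\[
E(0)\le E(t)\le E(0)+\e\quad\text{for }0\le t\le\e,\qquad E(t)=E(0)\quad\text{for }t\ge\e .
\]
Unless the datum is magnetostatic, there are infinitely many such solutions.
\end{theorem}

We do not prove that the excess on $[0,\e]$ can be removed for every datum. It cannot be removed from the nonuniqueness statement, because of weak--strong uniqueness for smooth data. The next theorem has no excess and answers the second question.

\begin{theorem}\label{thm:wild}
In each of the following cases, $(u_0,B_0)$ is the initial datum of infinitely many Lagrangian weak solutions whose energy is constant on $[0,\infty[$, and of infinitely many whose energy is strictly decreasing on $[0,\infty[$.
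\begin{enumerate}
\item $B_0\in L^2(\T^d)$ is arbitrary, and $u_0$ belongs to a set, depending on $B_0$, that is dense among the solenoidal fields in $L^2(\T^d)$.
\item $u_0=k(x_2)\ee_1$ and $B_0=b(x_2)\ee_1$, where $k\in BV(\T)$ has a jump and $b\in L^2(\T)$ is arbitrary.
\end{enumerate}
\end{theorem}

For instance, $B_0$ may be a nonzero constant. For $d=2$, case (2) includes fields strong enough to suppress the linear Kelvin--Helmholtz instability~\cite{Ch}.

The method also gives an $h$-principle in which the magnetic field and the flow are approximated \emph{strongly}.

\begin{theorem}\label{thm:h}
Let $\bar u\in C^\infty([0,\infty[\times\T^d)$ be solenoidal with zero spatial mean, let $\bar X$ be its flow, and let $\bar B(t)$ be the push-forward of $B_0\in L^2(\T^d)$ by $\bar X_t$. For any $\e>0$ and $s<\infty$, there is a Lagrangian weak solution with $B(0)=B_0$ and $X_1=\bar X_1$, whose energy is constant on $[0,1]$, such that
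\[
\sup_{t\ge0}\Big\{\|u(t)-\bar u(t)\|_{L^1}+\|B(t)-\bar B(t)\|_{L^2}+\mathsf d_s(X_t,\bar X_t)\Big\}\le\e .
\]
\end{theorem}

\subsection{Strategy of the proof}

Let $H$ be the space of solenoidal $L^2$-fields with zero mean, and let $Dv$ be the symmetric part of $\na v$. For $v\in H$ and a vector-valued distribution $f$, set
\[
J(v)=\|Dv\|_{L^\infty}\in[0,\infty],\qquad \|f\|_*=\sup\big\{\langle f,\varphi\rangle:\ \varphi\in H\cap C^\infty,\ J(\varphi)\le1\big\}.
\]
The seminorm $\|f\|_*$ plays the role of the $L^1$-norm of a Reynolds stress with divergence $f$.

Let $I$ denote either $]0,\infty[$ or $[0,\infty[$. A \emph{motion on $I$} is a frozen-in triple $M=(u,B,X)$ whose velocity takes values in $H$ and is smooth on $I\times\T^d$. Its magnetic field is merely in $L^2$. We write $E_M$ for its energy and, for $t\in I$,
\[
\NN_M=\p_tu+\Div(u\otimes u-B\otimes B),\qquad \rho_M(t)=\|\NN_M(t)\|_*,\qquad \widehat E_M=E_M+4d\,\rho_M .
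\]
The supremum in Theorem~\ref{thm:h} defines a distance between triples, denoted by $\dist_s$. The core of the paper is the following lemma.

\begin{lemma}\label{lem:key}
Let $M=(u,B,X)$ be a motion on $I$, let $\zeta\in C_c^\infty(I;[0,1])$, and let $\gamma\in C(I)$ satisfy $\gamma\ge4d\rho_M$. For any $\eta>0$ and $s<\infty$ there is a motion $\widetilde M=(\tilde u,\widetilde B,\widetilde X)$ on $I$ with the following properties. It equals $M$ at all times outside $\supp\zeta$, and
\[
\widetilde B(0)=B(0),\qquad\widetilde X_1=X_1,\qquad\dist_s(\widetilde M,M)\le\eta .
\]
Moreover, at every time in $I$,
\begin{equation}\label{key}
\rho_{\widetilde M}\le(1-\zeta^2)\rho_M+\eta,\qquad
\Big|\|\tilde u-u\|_{L^2}^2-\zeta^2\gamma\Big|\le\eta,\qquad
\Big|E_{\widetilde M}-E_M-\tfrac12\zeta^2\gamma\Big|\le\eta .
\end{equation}
\end{lemma}

As in~\cite{EPP}, we perturb by composing the flow with diffeomorphisms, so the induction equation never acquires an error. The dipoles of~\cite{BCK,Li} are unsuitable here: they trap fluid and drag the field lines along their whole path. We make two changes.

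First, our block moves faster than the fluid inside it. Each particle is overtaken in a short time and suffers a bounded strain, and appreciable strain occurs only in a thin trail. Second, the block moves back and forth, and the return trip undoes the deformation exactly. Hence the strain does not accumulate, although the number of trips tends to infinity. The block is a variant of the intermittent jets of Buckmaster--Colombo--Vicol~\cite{BCV}, with the temporal corrector of Buckmaster--Vicol~\cite{BV}. Its speed varies in time, as for the accelerating jets of Cheskidov--Luo~\cite{CL}. What we add is the control of its Lagrangian flow.

A further idea is needed to start the iteration. The glueing in~\cite{Li} uses global smooth 2D Euler flows, and no such supply of solutions is known for MHD. We instead damp the momentum equation by $\delta\,\p J(u)$, where $\p J$ is the subdifferential. This force has seminorm at most $\delta$, however rough $u$ may be, while the energy it dissipates controls $\int J(u)\dd t$. The flow is therefore bi-Lipschitz for all time.

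\subsection{Organisation}

Section~\ref{sec:prelim} contains the analytic tools and the building block. Lemma~\ref{lem:key} is proved in \S\ref{sec:pert}. The initial motion is constructed in \S\ref{sec:glue}, and the three theorems are proved in \S\ref{sec:proof}. In \S\ref{sec:remarks} we discuss magnetic invariants and open problems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}

We write $\|\cdot\|_s$ for the spatial $L^s$-norm and $\PP$ for the orthogonal projection onto $H$. Matrices carry the Hilbert--Schmidt norm, and $(\Div A)_i=\p_jA_{ij}$. The Galilean transformation
\[
(u,B,X)\mapsto\big(m+u(t,x-mt),\ B(t,x-mt),\ X_t+mt\big),\qquad m\in\R^d,
\]
preserves Lagrangian weak solutions and shifts the energy by a constant. \emph{We may thus assume that $u_0\in H$.}

The inequalities of Korn and Morrey give, for $v\in H$ and $1<s<\infty$,
\begin{equation}\label{korn}
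\|v\|_{W^{1,s}}\le C_sJ(v),\qquad \|v\|_{C^{1/2}}\le C\|v\|_{W^{1,2d}}\le CJ(v).
\end{equation}
Hence, for vector fields $f$, symmetric matrix fields $S$, and arbitrary matrix fields $A$,
\begin{equation}\label{star}
\|f-\PP f\|_*=0,\qquad\|f\|_*\le C\|f\|_1,\qquad \|\Div S\|_*\le\|S\|_1,\qquad\|\Div A\|_*\le C\|A\|_{3/2}.
\end{equation}
In particular, $\NN_M$ is continuous on $I$ with respect to $\|\cdot\|_*$ for every motion $M$ on $I$.

\subsection{Decomposition of the error}

\begin{lemma}\label{lem:HB}
Let $f=g+\Div S$, where $g,S\in L^1$ and $S$ is symmetric. For any $\eta>0$ there are finitely many $a_j\in C^\infty(\T^d)$ and unit vectors $\xi_j$ such that
\[
\Big\|f+\Div\sum_ja_j^2\,\xi_j\otimes\xi_j\Big\|_*\le\eta,\qquad\sum_j\|a_j\|_2^2\le2d\|f\|_*+\eta .
\]
\end{lemma}

\begin{proof}
By the Hahn--Banach theorem, the functional $D\varphi\mapsto\langle f,\varphi\rangle$ is represented by a symmetric matrix-valued measure of mass at most $\|f\|_*$. Let $R$ be its mollification at scale $\ell$, and denote the same mollification of other objects by a superscript $\ell$. Then $\|R\|_1\le\|f\|_*$ and
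\[
\|f+\Div R\|_*=\|f-f^\ell\|_*\le C\|g-g^\ell\|_1+\|S-S^\ell\|_1,
\]
which is less than $\eta/2$ for small $\ell$.

The field $R'=R+|R|\,{\rm Id}$ is continuous and positive semidefinite. Its trace is at most $2d|R|$, and $\|\Div(R'-R)\|_*=0$. Take a fine smooth partition of unity $\sum_k\psi_k^2=1$ and points $x_k\in\supp\psi_k$. Then $\sum_k\psi_k^2R'(x_k)$ is uniformly close to $R'$. Diagonalising each $R'(x_k)$ completes the proof.
\end{proof}

\subsection{Flows and frozen-in fields}

Approximation of $f$ by continuous functions shows the following, for $1\le s<\infty$ and measure-preserving maps $X_n$:
\begin{equation}\label{comp}
X_n\to X\text{ uniformly},\quad f_n\to f\text{ in }L^s\qquad\Longrightarrow\qquad f_n\circ X_n\to f\circ X\text{ in }L^s .
\end{equation}
Consequently, the class of frozen-in triples is \emph{closed} under convergence of $(u,B)$ in $L^2$ and of $X$ in every $\mathsf d_s$, locally uniformly in time.

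For bi-Lipschitz $X\in\mathcal S$, let $X_*f=(\na X\,f)\circ X^{-1}$. If $f\in L^2$ is solenoidal, then so is $X_*f$, because $\int X_*f\cdot\na\phi=\int f\cdot\na(\phi\circ X)$. It has the same mean as $f$, because $\int\na(X-\id)f=0$.

We say that $X_n\to X$ \emph{boundedly} if the maps $X_n\in\mathcal S$ are uniformly bi-Lipschitz and $X_n-X\to0$ in $W^{1,1}$. Then $X_n^{\pm1}\to X^{\pm1}$ uniformly, and $\na X_n$ is bounded and converges in measure. By dominated convergence and \eqref{comp},
\begin{equation}\label{push}
\mathsf d_s(X_n,X)\to0\ \text{ for all }s<\infty,\qquad (X_n)_*f_n\to X_*f\text{ in }L^2\ \text{ whenever }f_n\to f\text{ in }L^2 .
\end{equation}

\begin{lemma}\label{lem:flow}
Let $T\in\,]0,\infty]$, let $v\in C([0,T[;H)$ satisfy $\int_0^TJ(v)\dd t<\infty$, and let $B_0\in L^2$ be solenoidal.
\begin{enumerate}
\item The field $v$ has a unique flow $X_t\in\mathcal S$. It is uniformly bi-Lipschitz, and it extends to a path on $[0,T]$ that is continuous for bounded convergence.
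\item The field $B_v(t):=(X_t)_*B_0$ solves the induction equation, and
\begin{equation}\label{magn}
\tfrac12\|B_v(t)\|_2^2=\tfrac12\|B_0\|_2^2+\int_0^t\!\!\int B_v\otimes B_v:Dv\dd x\dd\tau .
\end{equation}
\item If $v_n$ are such fields, $\sup_n\int_0^TJ(v_n)\dd t<\infty$, and $v_n\to v$ in $L^1(0,T;W^{1,2d})$, then $B_{v_n}\to B_v$ in $L^2$, uniformly on $[0,T[$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{korn} we have $v\in L^1_tC_x$, so trajectories exist. Integrating $Dv$ along a segment, after mollification, gives
\[
|(v(x)-v(y))\cdot(x-y)|\le J(v)|x-y|^2 .
\]
Gr\"onwall's lemma now yields uniqueness and ${\rm Lip}(X_t^{\pm1})\le\Lambda:=\exp\int_0^TJ(v)\dd t$. It also shows that the flow $X'$ of another such field $v'$ satisfies
\begin{equation}\label{unif}
\|X_t'-X_t\|_\infty\le\Lambda\int_0^T\|v'-v\|_\infty\dd\tau .
\end{equation}
The spatial mollifications of $v$ satisfy $J(v^\ell)\le J(v)$. Their flows $X^\ell$ therefore converge uniformly to $X$, with gradients converging weakly-star. Thus $X_t$ preserves measure. Since $\na v^\ell(X^\ell)\to\na v(X)$ in $L^1_{t,x}$ by \eqref{comp}, we obtain
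\begin{equation}\label{grad}
\na X_t={\rm Id}+\int_0^t\na v(\tau,X_\tau)\,\na X_\tau\dd\tau .
\end{equation}
This gives the continuity on $[0,T]$.

(2) By \eqref{grad}, for a.e.\ $x$ the function $b=\na X_tB_0$ is absolutely continuous in $t$, with $\p_tb=\na v(X)b$. Hence $\p_t\frac12|b|^2=b\otimes b:Dv(X)$, which is \eqref{magn}. Similarly, for smooth $\phi=\phi(x)$,
\[
\frac{d}{dt}\int B_v\cdot\phi=\frac d{dt}\int b\cdot\phi(X)=\int(B_v\cdot\na v)\cdot\phi+B_v\cdot(v\cdot\na\phi).
\]
The first term on the right equals $-\int v\cdot(B_v\cdot\na\phi)$, since $\Div B_v=0$. This is the induction equation.

(3) The flows $X^n$ are uniformly bi-Lipschitz, and they converge uniformly by \eqref{unif}. By \eqref{grad},
\[
\p_t\big[(\na X)^{-1}\na X^n\big]=(\na X)^{-1}\big[\na v_n(X^n)-\na v(X)\big]\na X^n .
\]
The right-hand side tends to zero in $L^1_{t,x}$ by \eqref{comp}. Hence $X^n_{t_n}\to X_t$ boundedly whenever $t_n\to t\in[0,T]$. We conclude by \eqref{push} and the compactness of $[0,T]$.
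\end{proof}

Applying (2) on compact subintervals of $I$, we see that every motion solves the induction equation.

\subsection{The jet}

Fix $\chi_0\in C_c^\infty(\R^d)$, supported in the unit ball, with $\int(\p_2^2\chi_0)^2=1$. Let $\xi$ be a unit vector, and choose orthonormal coordinates $y$ on $\R^d$ with $y_1=x\cdot\xi$. For $0<\alpha<1$, define in these coordinates
\[
\chi(y)=\alpha\chi_0(\alpha^2y_1,y_2,\dots,y_d),\qquad V=(\p_2^2\chi,\,-\p_1\p_2\chi,\,0,\dots,0),\qquad g=(\p_2^2\chi)^2 .
\]
Let $S$ be the symmetric matrix field whose only nonzero entries are $S_{12}=S_{21}=\p_1\p_2\chi$ and $S_{22}=-2\p_1^2\chi$. Direct computation gives
\begin{equation}\label{jet1}
\Div V=0,\qquad\int V=0,\qquad\int g=1,\qquad\p_\xi V=\Div S .
\end{equation}
The support of $\chi$ has measure at most $C\alpha^{-2}$, and each $\p_1$ gains a factor $\alpha^2$. Therefore
\begin{equation}\label{jet2}
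\|V\|_\infty+\|S\|_1+\|g\|_2\le C\alpha,\qquad\|V\otimes V-g\,\xi\otimes\xi\|_1+\|\hat g\|_1\le C\alpha^2 .
\end{equation}
For the last term we used that the $L^1$-norm of the Fourier transform is invariant under linear changes of variables.

For compactly supported $h$, we denote by $h^r(x)=\sum_{k\in\Z^d}h((x+k)/r)$ its rescaled periodisation. The Fourier coefficients of $h^r$ are $r^d\hat h(rk)$.

\section{The perturbation lemma}\label{sec:pert}

In this section we prove Lemma~\ref{lem:key}. The core radius $r$ is always the last parameter to be chosen, and $o(\cdot)$ refers to $r\to0$ with all other parameters fixed.

\subsection{Perturbation by composition}

Let $K\subset I$ be compact. Consider a sequence, indexed by $r\to0$, of smooth paths of diffeomorphisms $\Phi_t\in\mathcal S$ with velocities $w=\p_t\Phi\circ\Phi^{-1}\in H$. We call the sequence \emph{thin} if $\Phi_t=\id$ for $t\notin K$ and for $t\in\{0,1\}$, and if
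\begin{equation}\label{thin}
\sup_{r,t}{\rm Lip}(\Phi_t^{\pm1})<\infty,\qquad\sup_t\big(\|\Phi_t-\id\|_{W^{1,1}}+\|w(t)\|_{3/2}\big)\to0 .
\end{equation}

\begin{lemma}\label{lem:compose}
Let $M=(u,B,X)$ be a motion on $I$ and let $\Phi$ be thin. Then
\[
\widetilde M=(\tilde u,\widetilde B,\widetilde X):=(w+\Phi_*u,\ \Phi_*B,\ \Phi\circ X)
\]
is a motion on $I$, and $\dist_s(\widetilde M,M)\to0$ for each $s<\infty$. Moreover, uniformly in $t\in I$,
\[
\|\tilde u-u-w\|_2\to0,\qquad\big\|\NN_{\widetilde M}-\NN_M-\p_tw-\Div(w\otimes w)\big\|_*\to0 .
\]
\end{lemma}

\begin{proof}
The chain rule gives \eqref{frozen} for $\widetilde M$. Put $z=\Phi_*u\in H$; this field is bounded uniformly in $r$ and $t\in K$. By \eqref{push} and the compactness of $K$,
\begin{equation}\label{conv}
z\to u,\qquad\Phi_*\p_tu\to\p_tu,\qquad\widetilde B\to B\qquad\text{in $L^2$, uniformly in $t$}.
\end{equation}
Next, $\na\widetilde X=\na\Phi(X)\na X$ and $\na\widetilde X^{-1}=(\na X^{-1})(\Phi^{-1})\na\Phi^{-1}$. Thus $\mathsf d_s(\widetilde X_t,X_t)\to0$ uniformly, by H\"older's inequality, \eqref{comp}, and \eqref{push}.

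It remains to treat $\NN_{\widetilde M}$. Differentiating $z\circ\Phi=\na\Phi\,u$ in time gives
\[
\p_tz+\Div(z\otimes w-w\otimes z)=\Phi_*\p_tu .
\]
Hence $\NN_{\widetilde M}-\NN_M-\p_tw-\Div(w\otimes w)$ equals
\[
(\Phi_*\p_tu-\p_tu)+2\Div(w\otimes z)+\Div(z\otimes z-u\otimes u)-\Div(\widetilde B\otimes\widetilde B-B\otimes B).
\]
Each term tends to zero in $\|\cdot\|_*$, by \eqref{star}, \eqref{thin}, and \eqref{conv}.
\end{proof}

Thus a thin perturbation does not feel the magnetic field. We now construct thin perturbations that generate a prescribed stress.

\subsection{Travelling jets}

Fix $a\in C^\infty(\T^d)$ and a unit vector $\xi$, and put
\[
f=\Div(a^2\xi\otimes\xi)=(\p_\xi a^2)\,\xi .
\]
Let $N\in\mathbb N$, and let $z$ range over the $N^d$ points of $N^{-1}\Z^d/\Z^d$. The jets are centred at $c_z=z+\theta\xi$, where $\theta$ ranges over a bounded interval $[-\Theta,\Theta]$. With $\nu=(Nr)^d$, define
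\begin{gather*}
U^\flat(\theta,x)=\sum_za(c_z)V^r(x-c_z),\qquad G(\theta,x)=\sum_za^2(c_z)g^r(x-c_z),\\
U=U^\flat+\PP(G\xi)-\tfrac12\nu\theta\,\PP f .
\end{gather*}
Then $U$ is smooth and $U(\theta)\in H$. For small $r$, the summands in each sum have disjoint supports.

\begin{lemma}\label{lem:U}
There is a constant $C_a$, independent of $N$, $\alpha$, and $\Theta$, such that, uniformly for $|\theta|\le\Theta$,
\begin{align}
\|\p_\theta U+\Div(U\otimes U)-\tfrac12\nu f\|_*&\le C_a(\alpha+N^{-1/2})\nu+o(\nu),\label{U1}\\
\|U+\tfrac12\nu\theta f\|_*&\le C_a\nu+o(\nu),\label{U2}\\
\|U\|_2^2&\le\big(\|a\|_2^2+C_a(\alpha+N^{-1})\big)\nu+o(\nu),\label{U3}\\
\|U\|_{3/2}&=o(\nu^{1/2}).\label{U4}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{korn}, the test fields $\varphi$ in the definition of $\|\cdot\|_*$ are bounded in $C^{1/2}$. Let $h\in C_c^\infty(\R^d)$ and $\psi\in C^\infty(\T^d)$. Freezing $\varphi$ at the centres produces a Riemann sum, so that
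\begin{equation}\label{riemann}
\int\sum_z\psi(c_z)h^r(x-c_z)\,\varphi(x)\dd x=\nu\Big(\int h\Big)\Big(\int\psi\varphi+O(N^{-1/2})\Big)+o(\nu),
\end{equation}
uniformly in $\varphi$ and $\theta$. The constant in $O(\cdot)$ depends only on $\psi$ and $d$.

By \eqref{jet1},
\[
\p_\theta U^\flat=\sum_z(\p_\xi a)(c_z)V^r(\cdot-c_z)-\Div\sum_za(c_z)S^r(\cdot-c_z).
\]
The first sum has seminorm $o(\nu)$, by \eqref{riemann} and $\int V=0$. The second term has seminorm at most $C_a\alpha\nu$, by \eqref{jet2}. The bounds \eqref{jet2} also give
\begin{equation}\label{L2}
\|U^\flat\|_2^2\le\big(\|a\|_2^2+C_a(\alpha^2+N^{-1})\big)\nu,\qquad\|U-U^\flat\|_2\le C_a\alpha\nu^{1/2}+o(\nu^{1/2}),
\end{equation}
as well as $\|U^\flat\otimes U^\flat-G\,\xi\otimes\xi\|_1\le C_a\alpha^2\nu$. It follows that
\[
\|U\otimes U-G\,\xi\otimes\xi\|_1\le C_a\alpha\nu+o(\nu).
\]
In the two main terms the derivatives of $g^r$ cancel:
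\[
\p_\theta(G\xi)+\Div(G\,\xi\otimes\xi)=\sum_z(\p_\xi a^2)(c_z)\,g^r(\cdot-c_z)\,\xi .
\]
By \eqref{riemann}, this differs from $\nu f$ by at most $C_aN^{-1/2}\nu+o(\nu)$ in seminorm. The last term of $U$ contributes $-\frac12\nu\PP f$ to $\p_\theta U$. This proves \eqref{U1}.

Estimate \eqref{U2} follows from $\|U^\flat\|_*=o(\nu)$ and $\|G\|_1\le C_a\nu$, and \eqref{U3} follows from \eqref{L2}. Finally, $\PP$ is bounded on $L^{3/2}$, so $\|U\|_{3/2}=O(r^{2d/3})=o(r^{d/2})$.
\end{proof}

\subsection{Key estimate for the distortion}

Let $\Psi_\theta$ be the flow of $U$, that is, $\p_\theta\Psi=U(\theta,\Psi)$ and $\Psi_0=\id$. Although $\na U$ is of size $1/r$, the gradient of $\Psi$ stays bounded.

\begin{lemma}\label{lem:distortion}
If $\alpha$ is small enough, depending only on $a$ and $N$, then
\[
\limsup_{r\to0}\sup_{|\theta|\le\Theta}{\rm Lip}(\Psi_\theta^{\pm1})<\infty,\qquad\sup_{|\theta|\le\Theta}\|\Psi_\theta-\id\|_{W^{1,1}}\to0 .
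\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} The symbol of $\PP$ has norm at most one, so
\[
\|\PP(g^r\xi)\|_\infty\le\sum_{k\in\Z^d}r^d|\hat g(rk)|\longrightarrow\|\hat g\|_1\le C\alpha^2 .
\]
Thus $\|U\|_\infty\le C_a(\alpha+N^d\alpha^2)+o(1)$. We fix $\alpha$ so that
\begin{equation}\label{slow}
\|U\|_\infty\le\tfrac12\qquad\text{for all small }r.
\end{equation}
In the rest of the proof, $C$ may depend on every parameter except $r$.

\textbf{Step 2.} Write $|x|_\T$ for the distance from $x$ to $\Z^d$. We claim that
\begin{equation}\label{tail}
|\na U(\theta,x)|\le C\sum_z\frac{r^d}{(r+|x-c_z|_\T)^{d+1}} .
\end{equation}
This is clear for the first and the last term of $U$. For the middle term, the Fourier series gives $\|\na\PP(g^r\xi)\|_\infty\le C/r$, which suffices where $|x|_\T\le2\alpha^{-2}r$. Elsewhere $g^r$ vanishes, and $\na\PP(g^r\xi)=-\na^2\p_\xi\Delta^{-1}g^r$. The third derivatives of the periodic Green function are bounded by $C|x|_\T^{-d-1}$. Moreover, $g^r$ has mass $r^d$ and is supported in $\{|x|_\T\le\alpha^{-2}r\}$. The claim follows.

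\textbf{Step 3.} Fix $x\in\R^d$ and follow its trajectory in the frame of the jets: $y(\theta)=\Psi_\theta(x)-\theta\xi$. By \eqref{slow},
\[
\frac{d}{d\theta}\,y\cdot\xi\le-\frac12,\qquad|y(\theta)-x|\le2\Theta .
\]
Hence only the points $k\in N^{-1}\Z^d$ with $|k-x|\le2\Theta+\sqrt d$ enter \eqref{tail} along this trajectory, and there are at most $C$ of them. For each of them, the substitution $\sigma=(y(\theta)-k)\cdot\xi$ gives
\[
\int_{-\Theta}^\Theta\frac{r^d\dd\theta}{(r+|y(\theta)-k|)^{d+1}}\le2\int_\R\frac{r^d\dd\sigma}{(r+|\sigma|)^{d+1}}=\frac4d .
\]
Therefore $\int_{-\Theta}^\Theta|\na U(\theta,\Psi_\theta(x))|\dd\theta\le C$. Gr\"onwall's lemma then bounds $\na\Psi_\theta$ and its inverse matrix.

\textbf{Step 4.} By \eqref{tail} we have $\|\na U\|_1\le Cr^{d-1}$. Since $\Psi_\theta$ preserves measure, Step 3 yields
\[
\|\Psi_\theta-\id\|_{W^{1,1}}\le C\int_{-\Theta}^\Theta\|U\|_{W^{1,1}}\dd\theta'\le Cr^{d-1}.
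\]
This tends to zero because $d\ge2$.
\end{proof}

\subsection{Retracing the path}

We now let $\theta$ oscillate rapidly in time. The deformation depends only on the current value of $\theta$, so the number of oscillations does not affect it.

\begin{proposition}\label{prop:stress}
Let $a\in C^\infty(\T^d)$, $|\xi|=1$, $\beta\in C_c^\infty(I)$, and $\eta>0$. There is a thin sequence with $K=\supp\beta$ such that, for small $r$ and all $t\in I$,
\[
\big\|\p_tw+\Div(w\otimes w)-\beta^2\Div(a^2\xi\otimes\xi)\big\|_*\le\eta,\qquad\|w\|_2^2\le2\beta^2\|a\|_2^2+\eta .
\]
\end{proposition}

\begin{proof}
Let $L\ge1$ and $\Theta=L\|\beta\|_\infty$. Let $\mu\to\infty$ through $2\pi\mathbb N$, and determine $r$ by $\nu L^2\mu^2=2$. Set
\[
\theta(t)=L\beta(t)\sin\mu t,\qquad\Phi_t=\Psi_{\theta(t)},\qquad\text{so that}\quad w=\theta'\,U(\theta).
\]
Uniformly in $t$,
\[
\nu\theta'^2=2\beta^2\cos^2\mu t+o(1),\qquad\nu\theta''=-\frac2L\beta\sin\mu t+o(1),\qquad\frac\nu2(\theta'^2-\theta\theta'')=\beta^2+o(1).
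\]
The function $\theta$ vanishes outside $\supp\beta$ and at $t=0,1$. Hence the sequence is thin for small $\alpha$, by Lemma~\ref{lem:distortion} and \eqref{U4}. Moreover,
\[
\p_tw+\Div(w\otimes w)=\frac\nu2(\theta'^2-\theta\theta'')f+\theta'^2\Big[\p_\theta U+\Div(U\otimes U)-\frac\nu2f\Big]+\theta''\Big[U+\frac\nu2\theta f\Big].
\]
By \eqref{U1} and \eqref{U2}, this differs from $\beta^2f$ in seminorm by at most $C(\alpha+N^{-1/2}+L^{-1})+o(1)$, where $C$ depends only on $a$ and $\beta$. By \eqref{U3},
\[
\|w\|_2^2\le2\beta^2\|a\|_2^2+C(\alpha+N^{-1})+o(1).
\]
It remains to choose first $N$ and $L$ large, and then $\alpha$ small.
\end{proof}

\subsection{Energy corrector}

The kinetic energy of the jets oscillates in time. To prescribe the energy at every instant, we add two shear layers that are out of phase.

\begin{proposition}\label{prop:pump}
Let $\beta\in C_c^\infty(I)$ and $\eta>0$. There is a thin sequence with $K=\supp\beta$ such that, for small $r$ and all $t\in I$,
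\[
\|\p_tw+\Div(w\otimes w)\|_*\le\eta,\qquad\big|\|w\|_2^2-\beta^2\big|\le\eta .
\]
\end{proposition}

\begin{proof}
Take $\phi_1,\phi_2\in C_c^\infty(\R)$ whose derivatives are orthonormal in $L^2(\R)$. Let $\mu\to\infty$ through $2\pi\mathbb N$, and determine $r$ by $L^2r^3\mu^2=1$. Using one-dimensional periodisations, set
\[
h(t,x_2)=Lr^2\beta(t)\big[\sin\mu t\;\phi_1^r(x_2)+(1-\cos\mu t)\,\phi_2^r(x_2)\big],\qquad\Phi_t(x)=x+\p_2h\;\ee_1 .
\]
Then $w=\p_t\p_2h\,\ee_1$. We have $|\p_2^2h|\le CL$ and $|w|\le Cr^{-1/2}$, and $h(t)$ is supported on a set of measure $O(r)$. So the sequence is thin. By orthonormality,
\[
\|w\|_2^2=L^2r^3\mu^2\beta^2(\cos^2\mu t+\sin^2\mu t)+o(1)=\beta^2+o(1).
\]
Finally, $\Div(w\otimes w)=0$ and $\p_tw=\Div\big[\p_t^2h\,(\ee_1\otimes\ee_2+\ee_2\otimes\ee_1)\big]$. Since $\|\p_t^2h\|_1\le CLr^3\mu^2=C/L$, it suffices to take $L$ large.
\end{proof}

\subsection{Conclusion}

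\begin{proof}[Proof of Lemma~\ref{lem:key}]
It is enough to obtain the estimates with $C\eta$ in place of $\eta$, for $\eta\le1$ and $C$ independent of $\eta$.

\textbf{Step 1.} By the continuity of $\NN_M$, we may write $\zeta^2=\sum_i\beta_i^2$ with finitely many $\beta_i\in C_c^\infty(I)$, and pick times $t_i\in I$, such that
\[
\|\NN_M(t)-\NN_M(t_i)\|_*\le\eta\qquad\text{for }t\in\supp\beta_i .
\]
Lemma~\ref{lem:HB}, applied to $\NN_M(t_i)$, provides amplitudes $a_{ij}$ and directions $\xi_{ij}$.

\textbf{Step 2.} Apply Proposition~\ref{prop:stress} and Lemma~\ref{lem:compose} to the triples $(a_{ij},\xi_{ij},\beta_i)$, one after another. At each step the sum of the previous velocity increments is a bounded function, while the new increment can be made arbitrarily small in $L^\infty_tL^1_x$. So their scalar product in $L^2$ is as small as we please. Choosing all tolerances small, we arrive at a motion $M'$ with velocity $u'$ such that $\dist_s(M',M)\le\eta$ and
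\begin{gather*}
\Big\|\NN_{M'}-\NN_M-\sum_{i,j}\beta_i^2\Div(a_{ij}^2\xi_{ij}\otimes\xi_{ij})\Big\|_*\le\eta,\\
m(t):=\|u'-u\|_2^2\le2\sum_{i,j}\beta_i^2\|a_{ij}\|_2^2+\eta .
\end{gather*}
By Step 1, it follows that
\[
\|\NN_{M'}-(1-\zeta^2)\NN_M\|_*\le3\eta,\qquad m\le4d\zeta^2\rho_M+C\eta\le\zeta^2\gamma+C\eta .
\]

\textbf{Step 3.} The continuous function $(\zeta^2\gamma-m)_+$ vanishes wherever $\zeta$ does. Hence it is uniformly within $\eta$ of $\beta^2$, for some $\beta\in C_c^\infty(I)$ supported in $\supp\zeta$. Perturb $M'$ by Proposition~\ref{prop:pump} with this $\beta$, treating the scalar product as in Step 2. The resulting motion $\widetilde M$ satisfies $\dist_s(\widetilde M,M)\le2\eta$ and the first two estimates in \eqref{key}. The third follows from the identity
\[
E_{\widetilde M}-E_M-\tfrac12\|\tilde u-u\|_2^2=\langle u,\tilde u-u\rangle+\tfrac12\big(\|\widetilde B\|_2^2-\|B\|_2^2\big),
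\]
since $\|u\|_\infty$ and $\|B\|_2$ are bounded on $\supp\zeta$. All the diffeomorphisms used equal the identity outside $\supp\zeta$ and at $t=0,1$, which gives the remaining assertions.
\end{proof}

\section{The motion initialising the iteration: damping and glueing}\label{sec:glue}

Fix $B_0$. By an \emph{approximate solution} on $[0,T[$ we mean a bounded $v\in C([0,T[;H)$ with $\int_0^TJ(v)\dd t<\infty$. With $B_v$ as in Lemma~\ref{lem:flow}, put
\[
\Sigma_v=B_v\otimes B_v-v\otimes v\in C([0,T[;L^1),\qquad E_v=\tfrac12\|v\|_2^2+\tfrac12\|B_v\|_2^2 .
\]
We say that $v$ has \emph{defect at most} $\delta(t)$ if, for each $\varphi\in H\cap C^\infty$, the function $\langle v,\varphi\rangle$ is locally absolutely continuous and
\begin{equation}\label{defect}
\Big|\frac d{dt}\langle v,\varphi\rangle+\int\Sigma_v:D\varphi\dd x\Big|\le\delta(t)J(\varphi)\qquad\text{for a.e. }t.
\end{equation}
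Approximate solutions can be concatenated, the later one being started from the terminal pair $(v,B_v)$ of the earlier one.

\subsection{The gradient flow of $J$}

We use the following theorem of Brezis~\cite[Th\'eor\`emes 3.1 and 3.2]{Br}. \emph{Let $\mathcal F$ be a convex, lower semicontinuous function with dense domain on a Hilbert space. For each $y_0$ there is a continuous curve $y$ on $[0,\infty[$, locally Lipschitz on $]0,\infty[$, such that $y(0)=y_0$ and $-y'\in\p\mathcal F(y)$ a.e.}

The theorem applies on $H$ to $\mathcal F=\delta J-\langle f,\cdot\rangle$, for any $\delta>0$ and $f\in H$. As $J$ is even and positively homogeneous of degree one, the inclusion means that, for a.e.\ $t$,
\begin{equation}\label{brezis}
y'=f-\delta\lambda,\qquad\langle\lambda,y\rangle=J(y),\qquad|\langle\lambda,\varphi\rangle|\le J(\varphi)\quad\text{for all }\varphi\in H.
\end{equation}
In particular $\frac d{dt}\frac12\|y\|_2^2=\langle f,y\rangle-\delta J(y)$, so $J(y)$ is integrable on bounded time intervals.

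\subsection{The damped evolution}

\begin{lemma}\label{lem:damped}
For any $u_0\in H$ and $\delta>0$, there is an approximate solution $v$ on $[0,\infty[$ with $v(0)=u_0$ and defect at most $2\delta$, such that
\begin{equation}\label{dissip}
E_v(t)+\frac\delta2\int_0^tJ(v)\dd\tau\le E_v(0)\qquad\text{for all }t\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1.} Let $t_0=0$, and suppose that $v$ is defined up to time $t_j$. Choose a smooth symmetric matrix field $\Sigma_j$ with $\|\Sigma_j-\Sigma_v(t_j)\|_1\le\delta/4$. Continue $v$ by \eqref{brezis} with $f=\PP\Div\Sigma_j$, until the first time $t_{j+1}>t_j$ at which $\|\Sigma_j-\Sigma_v(t)\|_1=\delta/2$. If there is no such time, set $t_{j+1}=\infty$ and stop.

On $[t_j,t_{j+1}[$ the defect is at most $\delta+\delta/2$. By \eqref{magn} and $\int v\otimes v:Dv=0$,
\[
E_v'=-\delta J(v)+\int(\Sigma_v-\Sigma_j):Dv\dd x\le-\frac\delta2J(v).
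\]
So \eqref{dissip} holds as long as $v$ is defined.

\textbf{Step 2.} It remains to exclude that $t_j\nearrow T<\infty$. In that case $\int_0^TJ(v)\dd t<\infty$ by \eqref{dissip}. By Lemma~\ref{lem:flow}(1) and \eqref{push}, $B_v(t)$ converges in $L^2$ as $t\nearrow T$.

We claim that $v(t)$ converges as well. Since $\|\Sigma_j\|_1\le2E_v(0)+\delta$, we have $|\langle v',\varphi\rangle|\le CJ(\varphi)$ for all $\varphi\in H$, with $C$ independent of $j$. Hence, for $\sigma<t<T$,
\[
\tfrac12\|v(t)-v(\sigma)\|_2^2=\int_\sigma^t\langle v',v-v(\sigma)\rangle\dd\tau\le C\int_\sigma^TJ(v)\dd\tau+C(T-\sigma)J(v(\sigma)).
\]
As $J(v)$ is integrable, the right-hand side tends to zero along some sequence $\sigma\nearrow T$. This proves the claim.

Thus $\Sigma_v(t)$ converges in $L^1$ as $t\nearrow T$. This contradicts $\|\Sigma_v(t_{j+1})-\Sigma_v(t_j)\|_1\ge\delta/4$.
\end{proof}

\subsection{The initial layer}

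To attain the datum strongly, we need a defect that vanishes at $t=0$. The flow must nevertheless be bi-Lipschitz, although $u_0$ is only in $L^2$.

\begin{lemma}\label{lem:layer}
For any $u_0\in H$ there is an approximate solution $v$ on $[0,1[$ with $v(0)=u_0$, whose defect is at most a continuous function vanishing at $t=0$.
\end{lemma}

\begin{proof}
Let $y$ solve \eqref{brezis} with $\delta=1$, $f=0$, and $y(0)=u_0$. Put $\Gamma(\sigma)=\sigma+\int_0^\sigma J(y)$, so that $\sigma\le\Gamma(\sigma)\le\sigma+\frac12\|u_0\|_2^2$. Let $\sigma(t)$ be the inverse function of $\sigma\mapsto\int_0^\sigma\Gamma^{-1/2}$. Then $\sigma'=\Gamma(\sigma)^{1/2}$ is continuous and vanishes at $t=0$, and
\[
\int_0^1J\big(y(\sigma(t))\big)\dd t\le\int_0^{\sigma(1)}\Gamma'\,\Gamma^{-1/2}\dd\sigma=2\,\Gamma(\sigma(1))^{1/2}<\infty .
\]

Let $\Sigma^\ell$ be the mollification of $B_0\otimes B_0-u_0\otimes u_0$ at scale $\ell$, and let $\ell(t)=t^{1/(2d+6)}$. Then
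\[
\|\PP\Div\Sigma^{\ell(t)}\|_{C^1}\le C\|\Sigma^{\ell(t)}\|_{C^3}\le Ct^{-1/2}.
\]
Therefore
\[
v(t)=y(\sigma(t))+\int_0^t\PP\Div\Sigma^{\ell(\tau)}\dd\tau
\]
is an approximate solution. Its defect is at most $\sigma'(t)+\|\Sigma^{\ell(t)}-\Sigma_v(t)\|_1$. This function is continuous and tends to zero as $t\searrow0$.
\end{proof}

\subsection{Temporal glueing}

\begin{lemma}\label{lem:glue}
Let $v$ be an approximate solution on $[0,\infty[$ with defect at most $\delta\in C([0,\infty[)$, and let $\eta>0$. For either choice of $I$, there is a motion $M=(u,B,X)$ on $I$ with $B(0)=B_0$ such that
\[
\|u-v\|_2+|E_M-E_v|\le\eta,\qquad\rho_M\le\delta+\eta\qquad\text{on }I.
\]
If $I=\,]0,\infty[$, then moreover $u(0)=v(0)$ and $\limsup_{t\searrow0}\rho_M(t)\le\delta(0)$.
\end{lemma}

\begin{proof}
Let $\{\psi_n\}_{n\ge1}\subset C_c^\infty(I)$ be a locally finite partition of unity on $I$. Let $v_n$ and $\Sigma_n$ be obtained from $v$ and $\Sigma_v$ by mollifying in space at scale $\ell_n$ and averaging smoothly over $[t,t+\ell_n]$. By \eqref{defect},
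\[
\|\p_tv_n-\Div\Sigma_n\|_*\le\delta_n(t):=\max_{[t,t+\ell_n]}\delta .
\]
Given $\kappa>0$, choose $\ell_n$ so small that
\begin{gather*}
(1+\|\psi_n'\|_\infty)\|v_n-v\|_2+\|\Sigma_n-\Sigma_v\|_1+\delta_n-\delta\le2^{-n}\kappa\qquad\text{on }\supp\psi_n,\\
\int\psi_n\|v_n-v\|_{W^{1,2d}}\dd t\le2^{-n}\kappa,\qquad\int\psi_nJ(v_n)\dd t\le\int\psi_nJ(v)\dd t+2^{-n}.
\end{gather*}
The last condition can be met because, by convexity, $J(v_n)$ is at most the time average of $J(v)$.

Set $u=\sum_n\psi_nv_n$ on $I$. Then $\p_tu=\sum_n\psi_n\p_tv_n+\sum_n\psi_n'(v_n-v)$, and so
\begin{equation}\label{glued}
\|u-v\|_2\le\kappa\,\omega(t),\qquad\|\p_tu-\Div\Sigma_v\|_*\le\delta+C\kappa\,\omega(t),\qquad\omega(t):=\sum_{n:\,t\in\supp\psi_n}2^{-n}\le1 .
\end{equation}
If $0\notin I$, then $\omega(t)\to0$ as $t\searrow0$, and $u$ extends continuously with $u(0)=v(0)$.

Since $\int_0^\infty J(u)\le\int_0^\infty J(v)+1$, Lemma~\ref{lem:flow} provides a motion $M=(u,B_u,X)$. By part (3) of that lemma, $B_u\to B_v$ in $L^2$, uniformly in time, as $\kappa\to0$. Hence $E_M-E_v$ and $\|\Sigma_u-\Sigma_v\|_1$ tend to zero uniformly. By \eqref{glued},
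\[
\rho_M\le\delta+C\kappa\,\omega+\|\Sigma_u-\Sigma_v\|_1 .
\]
If $0\notin I$, the last two terms vanish as $t\searrow0$. It remains to take $\kappa$ small.
\end{proof}

\begin{proposition}\label{prop:start}
Let $u_0\in H$, let $(u_0,B_0)$ be a datum of energy $E_0$ that is not magnetostatic, and let $\e>0$. There is a motion $M$ on $]0,\infty[$ with this datum such that
\[
\lim_{t\searrow0}\widehat E_M(t)=E_0,\qquad\sup_{t>0}\widehat E_M(t)<E_0+\e,\qquad\sup_{t\ge\e}\widehat E_M(t)<E_0 .
\]
\end{proposition}

\begin{proof}
Fix $0<\delta\le\e/(16d)$. If $\|\Div(B_0\otimes B_0)\|_*$ is positive, we also require that it exceed $2\delta$. For small $\tau>0$, let $v^\tau$ be given by Lemma~\ref{lem:layer} on $[0,\tau]$ and by Lemma~\ref{lem:damped} afterwards. If $\tau$ is small enough, then $v^\tau$ has defect at most $2\delta$ and energy at most $E_0+\e/4$.

We claim that $E_{v^\tau}(\e/2)<E_0$ for some such $\tau$. Otherwise \eqref{dissip} gives
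\[
\frac\delta2\int_\tau^{\e/2}J(v^\tau)\dd t\le E_{v^\tau}(\tau)-E_0\longrightarrow0\qquad\text{as }\tau\to0,
\]
and hence $\int_0^{\e/2}J(v^\tau)\dd t\to0$. On $[0,\e/2]$ we then have $v^\tau\to0$ in $L^2_{t,x}$. Also $B_{v^\tau}\to B_0$ in $L^2$, uniformly in time, by Lemma~\ref{lem:flow}(3). Integrating \eqref{defect} and passing to the limit, we find
\[
\Big|-\langle u_0,\varphi\rangle+t\int B_0\otimes B_0:D\varphi\dd x\Big|\le2\delta tJ(\varphi)\qquad\text{for a.e. }t\in[0,\e/2].
\]
Thus $u_0=0$ and $\|\Div(B_0\otimes B_0)\|_*\le2\delta$. By the choice of $\delta$ this seminorm vanishes, so the datum is magnetostatic. This contradiction proves the claim.

Fix such a $\tau$, and let $\Delta=E_0-E_{v^\tau}(\e/2)>0$. At time $\e/2$, restart by Lemma~\ref{lem:damped} with the parameter $\delta'=\min\{\delta,\Delta/(16d)\}$. The defect of the resulting $v$ is at most a continuous function $\bar\delta\le2\delta$, with $\bar\delta(0)=0$ and $\bar\delta=2\delta'$ on $[\e,\infty[$. Hence $E_v+4d\bar\delta$ is at most $E_0+3\e/4$ everywhere, and at most $E_0-\Delta/2$ on $[\e,\infty[$. We conclude by Lemma~\ref{lem:glue}.
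\end{proof}

\section{Proof of the main theorems; convex integration}\label{sec:proof}

\subsection{Iteration scheme}

\begin{proposition}\label{prop:iterate}
Let $M$ be a motion on $I$, and let $e\in C([0,\infty[)$ satisfy $e>\widehat E_M$ on $I$. If $0\notin I$, assume also that $e(0)=E_M(0)$. For any $\eta\in\,]0,1[$ and $s<\infty$, there are infinitely many Lagrangian weak solutions with energy $e$ whose distance $\dist_s$ from $M$ is at most $\eta$. They have the same $B(0)$ and $X_1$ as $M$, and also the same $u(0)$ if $0\notin I$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} Starting from $M_0=M$, we construct motions $M_q=(u_q,B_q,X^q)$ such that
\begin{equation}\label{strict}
\gamma_q:=e-E_{M_q}>4d\rho_{M_q}\qquad\text{on }I.
\end{equation}
The set $\{t\le q:\gamma_q(t)\ge2^{-q}\}$ is a compact subset of $I$. Choose $\zeta_q\in C_c^\infty(I;[0,1])$ equal to one on it. Let $M_{q+1}$ be given by Lemma~\ref{lem:key} with $\zeta_q$, $\gamma_q$, the exponent $s+q$, and a tolerance $\eta_q\le2^{-q-1}\eta$. By \eqref{key},
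\[
\gamma_{q+1}-4d\rho_{M_{q+1}}\ge\big(1-\tfrac12\zeta_q^2\big)\big(\gamma_q-4d\rho_{M_q}\big)-(1+4d)\eta_q .
\]
Nothing changes outside the compact set $\supp\zeta_q$. Hence \eqref{strict} persists if $\eta_q$ is small enough.

\textbf{Step 2.} Fix $T\ge1$, and let $m_q=\max_{[0,T]}\gamma_q$. For $q\ge T$, \eqref{key} gives $m_{q+1}\le\frac12m_q+2^{1-q}$. Thus $m_q\le C_T\,q\,2^{-q}$. On $[0,T]\cap I$ we also have
\[
\|u_{q+1}-u_q\|_2^2\le m_q+2^{-q},\qquad4d\rho_{M_q}\le m_q .
\]
Therefore $u_q$ converges in $C([0,T];L^2)$. Since $\dist_{s+q}(M_{q+1},M_q)\le\eta_q$, the fields $B_q$ converge in $L^2$ and the flows converge in every $\mathsf d_{s'}$, uniformly in time. The limit $(u,B,X)$ is a frozen-in triple with energy $e$, at distance at most $\eta$ from $M$. It has the stated values at $t=0$ and $t=1$.

\textbf{Step 3.} Each $M_q$ solves the induction equation, and the strong convergence in $L^2$ carries this over to the limit. For solenoidal $\varphi\in C_c^\infty(]0,T[\times\T^d)$,
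\[
\Big|\iint u_q\cdot\p_t\varphi+(u_q\otimes u_q-B_q\otimes B_q):\na\varphi\dd x\dd t\Big|\le\int_0^T\rho_{M_q}\|D\varphi\|_\infty\dd t\longrightarrow0 .
\]
The spatial mean of $\varphi$ does not contribute, as $u_q\in H$. Hence the momentum equation holds, the pressure being determined by $-\Delta p=\Div\Div(u\otimes u-B\otimes B)$.

Finally, the pair $(u,B)$ differs from that of $M$, because $e\ne E_M$, and it converges to that of $M$ as $\eta\to0$. So there are infinitely many distinct pairs.
\end{proof}

\subsection{Arbitrary data and the $h$-principle}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
For a magnetostatic datum with $u_0\in H$, take $(u,B,X)=(0,B_0,\id)$. Otherwise, let $M$ be given by Proposition~\ref{prop:start}, and set
\[
e(0)=E_0,\qquad e(t)=\max\big\{E_0,\ \widehat E_M(t)+\kappa\min\{t,1\}\big\}\quad\text{for }t>0.
\]
This function is continuous and exceeds $\widehat E_M$ for $t>0$. For small $\kappa>0$ it takes values in $[E_0,E_0+\e]$ and equals $E_0$ on $[\e,\infty[$. Now apply Proposition~\ref{prop:iterate}.
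\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:h}]
The triple $M=(\bar u,\bar B,\bar X)$ is a motion on $[0,\infty[$. Apply Proposition~\ref{prop:iterate} with any continuous $e>\widehat E_M$ that is constant on $[0,1]$.
\end{proof}

\subsection{Solutions without energy excess}

\begin{proof}[Proof of Theorem~\ref{thm:wild}]
It suffices to find a motion $M$ on $]0,\infty[$ with the given datum such that
\begin{equation}\label{margin}
h(t):=\inf_{\tau\ge t}\big(E_M(0)-\widehat E_M(\tau)\big)>0\qquad\text{for all }t>0 .
\end{equation}
Indeed, $h$ is continuous and nondecreasing. Proposition~\ref{prop:iterate} then applies both to $e\equiv E_M(0)$ and to the strictly decreasing function $e(t)=E_M(0)-\frac t{1+t}h(t)$.

\textbf{Case (1).} In the spirit of~\cite[\S5]{DS2}, we first run the iteration near $t=0$ only. Let $\bar u_0\in H$ and $\delta\in\,]0,1[$. Lemmas~\ref{lem:damped} and~\ref{lem:glue} give a motion $M_0$ on $[0,\infty[$ with initial magnetic field $B_0$ and initial velocity within $\delta$ of $\bar u_0$ in $L^2$, such that
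\[
\rho_{M_0}\le3\delta,\qquad E_{M_0}\le E_{M_0}(0)+\delta .
\]
The constant $e=E_{M_0}(0)+(12d+2)\delta$ then satisfies $e-\widehat E_{M_0}\ge\delta$.

We repeat Step 1 of the proof of Proposition~\ref{prop:iterate} with different cutoffs. Take $\zeta_q(0)=1$, with $\supp\zeta_q\subset[0,2^{-q}]$ so small that $\gamma_q\le2\gamma_q(0)$ there. Require in addition that $\eta_q\le\gamma_q(0)/4$. Then \eqref{key} gives
\[
\gamma_{q+1}(0)\le\tfrac34\gamma_q(0),\qquad\sup_{t\ge0}\|u_{q+1}-u_q\|_2^2\le3\gamma_q(0).
\]
So $M_q$ converges to a frozen-in triple $M$ with $E_M(0)=e$. Its initial magnetic field is $B_0$, and its initial velocity is within $C\sqrt\delta$ of $\bar u_0$.

On each interval $[t,\infty[$ with $t>0$, the sequence $M_q$ is eventually constant. Hence $M$ is a motion on $]0,\infty[$, and $\widehat E_M<e$ there. Since $M=M_0$ for $t>1$, we obtain \eqref{margin}. As $\bar u_0$ and $\delta$ are arbitrary, the initial velocities so obtained are dense.

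\textbf{Case (2).} We may assume that $k$ has zero mean. Let $k_\tau=P_\tau\star k$, where $P_\tau$ is the heat kernel on $\R$. For $c\in\,]0,1[$, set
\[
\tau(t)=\Big(\frac{ct}{1+t}\Big)^2,\qquad u=k_{\tau(t)}(x_2)\ee_1,\qquad B=B_0,\qquad X_t(x)=x+\int_0^tu(t',x)\dd t' .
\]
Since $\|k_\tau'\|_s\le C\tau^{-(1-1/s)/2}$, the function $t\mapsto\|\na u(t)\|_s$ is integrable near $t=0$ for each $s<\infty$. Also, $X_t$ preserves $x_2$, and $\na X_t\,\ee_1=\ee_1$. So $M=(u,B,X)$ is a motion on $]0,\infty[$.

We have $\NN_M=\Div\big[\tau'k_\tau'(\ee_1\otimes\ee_2+\ee_2\otimes\ee_1)\big]$ and $\tau'\le2c\sqrt\tau$. Therefore
\[
\rho_M\le3c\,|k|_{BV}\sqrt\tau .
\]
The jump of $k$ gives $\|k(\cdot+y)-k\|_2^2\ge c_0|y|$ for small $|y|$. Hence
\[
E_M(0)-E_M(t)=\frac14\int_\R P_{2\tau}(y)\,\|k(\cdot+y)-k\|_2^2\dd y\ge c_1\sqrt\tau,
\]
where $c_0,c_1>0$ depend only on $k$. If $12dc\,|k|_{BV}\le c_1/2$, then $h(t)\ge\frac{c_1}2\sqrt{\tau(t)}$. This proves \eqref{margin}.
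\end{proof}

\section{Concluding remarks}\label{sec:remarks}

\subsection{Magnetic invariants}

The solutions above lose no magnetic topology, whatever their energy does. Let $(u,B,X)$ be a Lagrangian weak solution, and assume that $B_0$ has zero mean. The chain rule may be used for compositions of $H^1$-functions with maps in $\mathcal S$, as one sees by smoothing the function and using \eqref{comp}.

For $d=2$, write $B_0=\na^\perp A_0$ with $A_0\in H^1$. Then \eqref{frozen} says that $B(t)=\na^\perp A(t)$ for $A(t)=A_0\circ X_t^{-1}$. Thus the distribution function of the magnetic potential is conserved, in agreement with~\cite{FL}, and its level sets are moved by homeomorphisms.

For $d=3$, write $B_0=\operatorname{curl}A_0$ with $A_0\in H^1\subset L^6$. The pull-back $A(t)=(\na X_t^{-1})^{\top}A_0\circ X_t^{-1}$ lies in $L^2$ and is a vector potential of $B(t)$. Moreover, $A(t)\cdot B(t)=(A_0\cdot B_0)\circ X_t^{-1}$. Hence the magnetic helicity is conserved.

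In any dimension, \eqref{frozen} shows that a bounded $B_0$ gives $B\in C([0,\infty[;L^s)$ for every $s<\infty$. If $B_0\ne0$ a.e., then $B(t)\ne0$ a.e.\ for all $t$.

\subsection{Open problems}

The following questions are not settled here.
\begin{itemize}
\item Does every finite-energy datum for planar ideal MHD have a weak solution with $E(t)\le E(0)$ for all $t$, as is true for the Euler equations~\cite{DW}?
\item Our construction controls the velocity only in $L^2$. Can a bounded, or a continuous, planar solution with nowhere vanishing magnetic field dissipate energy?
\item Is any of the dissipative solutions of Theorem~\ref{thm:wild} a limit of viscous and resistive flows?
\end{itemize}

\begin{thebibliography}{99}

\bibitem{BBV} R.~Beekie, T.~Buckmaster, and V.~Vicol, Weak solutions of ideal MHD which do not conserve magnetic helicity, \emph{Ann. PDE} 6 (2020).

\bibitem{Br} H.~Brezis, \emph{Op\'erateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert}, North-Holland, 1973.

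\bibitem{BLN} A.~C.~Bronzi, M.~C.~Lopes Filho, and H.~J.~Nussenzveig Lopes, Wild solutions for 2D incompressible ideal flow with passive tracer, \emph{Commun. Math. Sci.} 13 (2015).

\bibitem{BCK} E.~Bru\`e, M.~Colombo, and A.~Kumar, Flexibility of two-dimensional Euler flows with integrable vorticity, arXiv:2408.07934.

\bibitem{BCV} T.~Buckmaster, M.~Colombo, and V.~Vicol, Wild solutions of the Navier--Stokes equations whose singular sets in time have Hausdorff dimension strictly less than 1, \emph{J. Eur. Math. Soc.} 24 (2022).

\bibitem{BV} T.~Buckmaster and V.~Vicol, Nonuniqueness of weak solutions to the Navier--Stokes equation, \emph{Ann. of Math.} 189 (2019).

\bibitem{Ch} S.~Chandrasekhar, \emph{Hydrodynamic and Hydromagnetic Stability}, Clarendon Press, 1961.

\bibitem{CL} A.~Cheskidov and X.~Luo, $L^2$-critical nonuniqueness for the 2D Navier--Stokes equations, \emph{Ann. PDE} 9 (2023).

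\bibitem{DS1} C.~De Lellis and L.~Sz\'ekelyhidi Jr., The Euler equations as a differential inclusion, \emph{Ann. of Math.} 170 (2009).

\bibitem{DS2} C.~De Lellis and L.~Sz\'ekelyhidi Jr., On admissibility criteria for weak solutions of the Euler equations, \emph{Arch. Ration. Mech. Anal.} 195 (2010).

\bibitem{DW} J.~Demmel and E.~Wiedemann, Global existence of admissible weak solutions for the incompressible Euler equations, arXiv:2612.15427.

\bibitem{EPP} A.~Enciso, J.~Pe\~nafiel-Tom\'as, and D.~Peralta-Salas, H\"older continuous dissipative solutions of ideal MHD with nonzero helicity, arXiv:2507.23749.

\bibitem{FL} D.~Faraco and S.~Lindberg, Proof of Taylor's conjecture on magnetic helicity conservation, \emph{Comm. Math. Phys.} 373 (2020).

\bibitem{FLS} D.~Faraco, S.~Lindberg, and L.~Sz\'ekelyhidi Jr., Bounded solutions of ideal MHD with compact support in space-time, \emph{Arch. Ration. Mech. Anal.} 239 (2021).

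\bibitem{FLS2} D.~Faraco, S.~Lindberg, and L.~Sz\'ekelyhidi Jr., Magnetic helicity, weak solutions and relaxation of ideal MHD, \emph{Comm. Pure Appl. Math.} 77 (2024).

\bibitem{GS1} M.~Giardi and L.~Sz\'ekelyhidi Jr., $C^{1/5^-}$ convex integration solutions of ideal MHD, arXiv:2604.12091.

\bibitem{GS2} M.~Giardi and L.~Sz\'ekelyhidi Jr., Onsager's conjecture for ideal magnetohydrodynamics, arXiv:2609.19506.

\bibitem{Li} S.~Li, Global weak solutions to the two-dimensional Euler equations with initial vorticity of arbitrary sign, arXiv:2611.39779.

\bibitem{MNY1} C.~Miao, Y.~Nie, and W.~Ye, On Onsager-type conjecture for the Els\"asser energies of the ideal MHD equations, preprint (2025).

\bibitem{MNY2} C.~Miao, Y.~Nie, and W.~Ye, Sharp non-uniqueness of weak solutions to 2D magnetohydrodynamic equations, arXiv:2605.25097.

\bibitem{Sz} L.~Sz\'ekelyhidi Jr., Weak solutions to the incompressible Euler equations with vortex sheet initial data, \emph{C. R. Math. Acad. Sci. Paris} 349 (2011).

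\bibitem{SW} L.~Sz\'ekelyhidi Jr. and E.~Wiedemann, Young measures generated by ideal incompressible fluid flows, \emph{Arch. Ration. Mech. Anal.} 206 (2012).

\bibitem{Wi} E.~Wiedemann, Existence of weak solutions for the incompressible Euler equations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 28 (2011).

\end{thebibliography}

\end{document}
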